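\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bR{\mathbb R}\def\bC{\mathbb C}\def\bH{\mathbb H}\def\bN{\mathbb N}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cF{\mathcal F}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cR{\mathcal R}
\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cW{\mathcal W}
\def\fg{\mathfrak g}\def\fh{\mathfrak h}\def\fl{\mathfrak l}\def\fs{\mathfrak s}
\def\GL{{\rm GL}}\def\tr{{\rm tr}\,}\def\sgn{{\rm sgn}\,}\def\ad{{\rm ad}\,}
\def\reg{{\rm reg}}\def\eps{\varepsilon}\def\inv{^{-1}}\def\de{\partial}

\begin{document}

\title[Guo--Jacquet transfer over the reals]{Guo--Jacquet symmetric spaces\\ and smooth transfer of Schwartz functions\\ over the reals}
\author{Claude}
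\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 22E30, 11F70; Secondary: 43A85}
\keywords{Orbital integrals, Smooth transfer, Schwartz functions, Symmetric spaces}

\begin{abstract}
The relative trace formulas of Guo and Jacquet compare orbital integrals on $\GL_{2n}/\GL_n\times\GL_n$ with orbital integrals on other forms of this space. The existence of smooth transfer is known for $n=1$ and over $p$-adic fields.

We prove it over the reals, for every $n$ and in both directions, for Schwartz functions and for compactly supported functions. We also show that, on the tangent spaces, transfer commutes with the Fourier transform.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G=\GL_{2n}(\bR)$, $H=\GL_n(\bR)\times\GL_n(\bR)$, and let $(G',H')$ be one of the pairs at lines 1--3 of Table \ref{list}. The symmetric spaces $S=G/H$ and $S'=G'/H'$ have the same complexification.

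The regular semisimple orbits of $H$ in $S$, and of $H'$ in $S'$, are labelled by real polynomials $P$ of degree $n$. A regular $P$ labels one orbit in $S$ and at most one in $S'$. If $f$ is a Schwartz function on either space, we denote by $\cO f(P)$ its integral over that orbit, weighted with the transfer factor, and we set $\cO f(P)=0$ when there is no orbit. Precise definitions are in Section \ref{preliminary}. Two functions $f$ on $S$ and $f'$ on $S'$ {\it match}, or are {\it transfers} of each other, if $\cO f=\cO f'$.

The smooth transfer conjecture is made of two assertions:
\begin{equation}\label{direct}
\text{\it Every $f'\in\cS(S')$ has a transfer in $\cS(S)$.}
\end{equation}
\begin{equation}\label{converse}
\begin{aligned}
&\text{\it If $f\in\cS(S)$ and $\cO f(P)=0$ whenever $P$ labels no orbit in $S'$,}\\
&\text{\it then $f$ has a transfer in $\cS(S')$.}
\end{aligned}
\end{equation}

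It is one of the local ingredients in the programme of Guo and Jacquet \cite{J,Gu} to extend to $\GL_{2n}$ Waldspurger's theorem on toric periods and central $L$-values; see \cite{CL} for the trace formula itself. That programme concerns a quadratic extension of number fields, and lines 1 and 2 are the cases met at a real place that does not split. Line 3 appears at a split real place, when general central simple algebras are allowed. At all other archimedean places the two sides are isomorphic.

The case $n=1$ goes back to Jacquet \cite{J}. Over $p$-adic fields, the existence of transfer for all $n$ is due to C.~Zhang \cite{Z1,Z2}. To our knowledge, the real case has remained open for $n\ge2$. The global results of \cite{FMW}, for instance, assume that the archimedean places split. We settle this case.

\begin{theorem}\label{main}
For every $n$ and each of the lines 1--3, \eqref{direct} and \eqref{converse} are true. They are also true with $S,S'$ replaced by their tangent spaces $X,X'$. In all cases, the transfer of a compactly supported function can be chosen with compact support.
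\end{theorem}

\begin{table}[ht]
\begin{center}\small
\begin{tabular}{|r||l|l|l|l|c|c|}
\hline
&$G'$&$H'$&$X$&$X'$&$I$&$\gamma$\\
\hline
1&$\GL_{2n}(\bR)$&$\GL_n(\bC)$&$M_n(\bR)^2$&$M_n(\bC)$&$(-\infty,0)$&$i$\\
2&$\GL_n(\bH)$&$\GL_n(\bC)$&$M_n(\bR)^2$&$M_n(\bC)$&$(0,\infty)$&$-i$\\
3&$\GL_n(\bH)$&$\GL_{n/2}(\bH)^2$&$M_n(\bR)^2$&$M_{n/2}(\bH)^2$&$\bR$&$1$\\
\hline
4&&$\GL_{n/2}(\bH)$&$M_n(\bR)$&$M_{n/2}(\bH)$&$\bR$&$i$\\
\hline
\end{tabular}
\end{center}
\medskip
\caption{A regular $P$ labels an orbit in $X'$ if and only if it has no root in $I$.}
\label{list}
\end{table}

Line 4, where $H=\GL_n(\bR)$ and both groups act by conjugation, is auxiliary. It belongs to the classical theory of Shelstad and Bouaziz \cite{Sh,Bo}. We treat it with the others because the induction requires it.

The Fourier transform $\cF$ on $X$ and $X'$ enters through the next statement, proved in Section \ref{sec-fourier}. Its $p$-adic analogue is obtained in \cite{Z1} by a global method. Our proof is local.

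\begin{theorem}\label{fourier}
At each line of Table \ref{list}, if $f\in\cS(X)$ and $f'\in\cS(X')$ match, so do $\cF f$ and $\gamma^n\cF f'$. Moreover, $\cF$ preserves the vanishing condition in \eqref{converse}.
\end{theorem}

Over a $p$-adic field, one deduces transfer from such a statement by descent and an uncertainty principle \cite{Wa,WZ,Z1}. Over $\bR$ this duality argument only gives a dense subspace of transferable functions, as in Xue's work \cite{X} on the Jacquet--Rallis comparison. For Kloosterman integrals, the archimedean difficulties were overcome in \cite{AG4}.

To go beyond density we use the scheme by which Fischer, Ricci and Yakimova \cite{FRY} extend spherical transforms on nilpotent Gelfand pairs to Schwartz functions. They treat functions that are flat on the singular set by reduction to smaller pairs. They handle the rest by a formula with a remainder of arbitrarily high order, derived from Geller \cite{Ge}. Finally, they control one Schwartz norm at a time, by an extension that depends on the norm.

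In our setting the smaller pairs are slices (Section \ref{sec-slices}). Orbital integrals are not smooth at the singular set, so there is no Taylor polynomial to subtract. We use instead a formula in which every term is a remainder, either for $f$ or for $\cF f$, or else has zero orbital integrals (Proposition \ref{geller}). Its algebraic content is a form of Harish-Chandra's homogeneity argument, known for these spaces from \cite{Se,JR,LS}. In Section \ref{sec-proof} the formula yields an a priori bound for each Schwartz norm of a suitable transfer. It follows that the transferable functions form a closed subspace.

\section{Preliminary facts}\label{preliminary}

\subsection{Invariants and orbital integrals}\hfill

\medskip

Each of our symmetric pairs consists of the unit group of a real central simple algebra $\cC$ of degree $2n$ and the centraliser of an element $\iota$, with $\iota^2=\pm1$ and $\tr\iota=0$. Traces and characteristic polynomials in such algebras are the reduced ones. For $(G,H)$, and for $(G',H')$ at line 3, $\iota={\rm diag}(1,-1)$ with blocks of equal size. For $(G',H')$ at lines 1 and 2,
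$$
\cC=M_n(\bC)\oplus M_n(\bC)j\ ,\qquad jZ=\bar Zj\ ,\qquad j^2=\eps\ ,\qquad\iota=i\ ,
$$
with $\eps=1$ and $\eps=-1$ respectively.

Let $\theta$ be conjugation by $\iota$, and let $\fh$, $\fs$ be its eigenspaces in $\cC$ for $1$, $-1$. The tangent space is $\fs$, and the symmetric space is realised as
$$
\{g\theta(g)\inv:g\in\cC^\times\}=\{s\in\cC:s\theta(s)=1,\ \tr(s\iota)=0\}\ .
$$
The group $\fh^\times$ acts on both by conjugation. Thus at lines 1--3 $X$ consists of the matrices $\left(\begin{smallmatrix}0&A\\B&0\end{smallmatrix}\right)$, and at lines 1, 2 $X'$ consists of the elements $Zj$. We write $X_n,X'_n$ when the rank must be specified. At lines 3, 4 with $n$ odd we put $X'_n=\varnothing$ and $\cS(X'_n)=0$.

Set $x^\natural=x^2$ on a tangent space, $s^\natural=\frac12(s+s\inv)$ on a symmetric space, and $x^\natural=x$ at line 4. These elements lie in $\fh$. At lines 1--3, their two components in $\fh_\bC=M_n(\bC)^2$ are intertwined by an off-diagonal block, which is generically invertible. So they have the same characteristic polynomial, and it is real. In all cases we call this polynomial $\rho(x)$. It belongs to
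$$
\cA_n=\{T^n+a_1T^{n-1}+\dots+a_n\}\cong\bR^n\ .
$$
For example, $\rho(A,B)=\det(T-AB)$ and $\rho(Zj)=\det(T-\eps Z\bar Z)$.

On $S$ and $X$ at lines 1, 2, the transfer factor $\omega$ is the sign of the determinant of the upper right block, and $\eta(h_1,h_2)=\sgn\det(h_1h_2)$. In all other cases, including the primed spaces, $\omega=\eta=1$. Then $\omega(h\cdot x)=\eta(h)\omega(x)$.

We call $P\in\cA_n$ {\it regular} if its roots are simple and, at lines 1--3, different from $0$ (tangent spaces) or from $\pm1$ (symmetric spaces). For the following facts see \cite{JR,Gu,Z1,Z2}. A nonempty regular fibre of $\rho$ is a single orbit. The stabiliser of a point $x$ in it is $T_P=(\bR[T]/P)^\times$, embedded by evaluation at $x^\natural$. Regular fibres are nonempty in $S$ and $X$, and they are nonempty in $X'$ exactly when $P$ has no root in the set $I$ of Table \ref{list}.

Haar measures on $\bR^\times$ and $\bC^\times$, fixed once, determine one on each $T_P$. On either side we define
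$$
\cO f(P)=\int_{H/T_P}f(h\cdot x)\,\omega(h\cdot x)\,dh\ ,\qquad\rho(x)=P\ .
$$

\subsection{Schwartz spaces}\hfill

\medskip

On a vector space we use the norms $\|f\|_{(p)}=\sum_{|\alpha|\le p}\sup(1+|x|)^p|\de^\alpha f|$. On a Nash manifold $Y$, i.e., a smooth semialgebraic one, $\cS(Y)$ is the Schwartz space of \cite{AG1}. Open subsets will always be semialgebraic. We need four facts from \cite{AG1}, \cite[Appendix B]{AG2} and \cite{AG3}.

\begin{enumerate}
\item[(S1)] $\cS(Y)$ is a nuclear Fr\'echet space, and $\cS(Y_1\times Y_2)=\cS(Y_1)\hat\otimes\cS(Y_2)$.
\item[(S2)] For $U$ open, $\cS(U)$ consists of the elements of $\cS(Y)$ vanishing to infinite order off $U$. Schwartz functions restrict to Schwartz functions on closed Nash submanifolds.
\item[(S3)] A finite open cover has a subordinate partition of unity by tempered functions. These are multipliers of $\cS$, and they remain tempered under pull-back by Nash maps.
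\item[(S4)] A surjective Nash submersion $Y_1\to Y_2$ has Nash sections over the members of a finite open cover of $Y_2$. Integration along its fibres, against a positive Nash density, maps $\cS(Y_1)$ onto $\cS(Y_2)$.
\end{enumerate}

\subsection{Invariant differential operators}\hfill

\medskip

If $X'\neq\varnothing$, then $(H,X)$ and $(H',X')$ are real forms of one complex representation $(H_\bC,V)$, compatibly with $\rho$. At lines 1, 2 the embedding is $Zj\mapsto(Z,\eps\bar Z)$, $h\mapsto(h,\bar h)$. The coefficients $\rho_j=a_j\circ\rho$ generate $\bC[V]^{H_\bC}$.

Let $q=-\rho_1$ at lines 1--3, and $q(x)=\frac12\tr x^2$ at line 4. This is a nondegenerate quadratic form. With $\langle x,y\rangle=q(x+y)-q(x)-q(y)$ and the self-dual measure, we set
$$
\cF f(y)=\int f(x)e^{2\pi i\langle x,y\rangle}\,dx\ .
$$

The algebra $\cW$ of differential operators on $V$ with polynomial coefficients acts on both $\cS(X)$ and $\cS(X')$. Let $\cW^H$ be its $H_\bC$-invariant subalgebra, and $\tau(\xi)$ the vector field generated by $\xi\in\fh_\bC$. For an invariant polynomial $a$, the operator $\cF\inv a\cF$ is given on the two sides by the same element of $\cW^H$.

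\begin{lemma}\label{weyl}
There is a smooth function $J>0$ on $\cA_n^\reg$, the same for $X$ and $X'$, such that on each side $\rho_*(f\omega\,dx)$ is a fixed positive multiple of $J\,\cO f\,dP$. The function $\cO f$ is smooth.

Each $D\in\cW^H$ preserves matching and the vanishing condition in \eqref{converse}. Moreover, $\cO(\tau(\xi)f)=0$ for all $\xi$.
\end{lemma}

\begin{proof}
At a point $x$ over a regular $P$, the action and $d\rho$ give an exact sequence
$$
0\to\bR[T]/P\to\fh\to X\to\bR^n\to0\ .
$$
The fibre measure $dx/dP$ differs from the orbit measure by the absolute value of the determinant of this sequence. Up to a constant, this can be computed after complexification, and it is invariant under $H_\bC$. Hence it depends only on $P$, and not on the real form. Smoothness of $\cO f$ follows from (S4), applied to $(u\circ\rho)f$ with $u\in C_c^\infty(\cA_n^\reg)$.

The transpose ${}^tD$ acts on $\bC[V]^{H_\bC}$ as a differential operator $\delta$ in the variables $a_j$. The identity ${}^tD(u\circ\rho)=(\delta u)\circ\rho$ passes from polynomials to smooth $u$, because at each point it only involves a finite jet of $u$. Since $\omega$ is locally constant over $\cA_n^\reg$, testing against $u\in C_c^\infty(\cA_n^\reg)$ gives $J\,\cO(Df)={}^t\delta(J\,\cO f)$ on both sides. This proves the assertions on $D$, as the vanishing condition is imposed on an open set. The last assertion follows from the invariance of the orbit measures.
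\end{proof}

\subsection{Property (T)}\hfill

\medskip

We need some freedom in the choice of spaces. Consider two Nash manifolds $Y,Y'$, each with a Nash map $\rho$ to a Nash manifold $\cB$. Assume that, for $b$ in a given subset $\cB^\reg$, the fibres over $b$ carry tempered measures $f\mapsto\cO f(b)$. Put
$$
E=\{f\in\cS(Y):\cO f=0\text{ off }\rho(Y')\}\ ,
$$
and define $E'\subset\cS(Y')$ symmetrically. We say that $(Y,Y')$ has {\it property} (T) if $\cO(E)=\cO(E')$. For our pairs, (T) is the conjunction of \eqref{direct} and \eqref{converse}.

For $U\subset\cB$ open, we write $Y^U=\rho\inv(U)$, and ``(T) over $U$'' refers to $(Y^U,Y'^U)$. A trivial example of (T) is $Y=Y'=\cB=\bR$ with $\cO f=f$.

\begin{lemma}\label{formal}\hfill
\begin{enumerate}
\item[(i)] The product of two pairs with {\rm(T)} has {\rm(T)}.
\item[(ii)] If {\rm(T)} holds, it holds over each open $U\subset\cB$.
\item[(iii)] If {\rm(T)} holds over finitely many open sets, it holds over their union.
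\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry, it is enough to transfer the elements of $E$.

(i) For $k=1,2$, let $Q_k=\cS(Y_k)/\ker\cO$ and $Q_k^0=E_k/\ker\cO$. The Fr\'echet space $\cM_k$ of matching pairs maps onto $Q_k^0$. Take $f$ in the space $E$ of the product. Its image $\beta\in Q_1\hat\otimes Q_2$ is a separately weak* continuous bilinear form on $Q_1^*\times Q_2^*$.

Evaluations at regular points span a weak* dense subspace of $Q_k^*$. Those at points off $\rho(Y'_k)$ span a weak* dense subspace of $(Q_k^0)^\perp$. Hence $\beta$ vanishes on $(Q_1^0)^\perp\times Q_2^*$ and on $Q_1^*\times(Q_2^0)^\perp$. The functor $\hat\otimes$ is exact on nuclear Fr\'echet spaces \cite{Tr}. Therefore $\beta\in Q_1^0\hat\otimes Q_2^0$, and $\beta$ lifts to $\cM_1\hat\otimes\cM_2$. The image of the lift in $\cS(Y'_1\times Y'_2)$ matches $f$.

(ii) There is a positive Nash function $\nu$ on $U$ whose extension by zero is continuous on $\cB$ \cite[Section 2.7]{BCR}. The graph of $1/(\nu\circ\rho)$ embeds $Y'^U$ as a closed Nash submanifold of $Y'\times\bR$. Given $f\in\cS(Y^U)$ with the vanishing condition, fix $\psi\in C_c^\infty(\bR)$ with $\psi(0)=1$. The function $f(y)\psi\big(t-1/\nu(\rho(y))\big)$ is Schwartz on $Y\times\bR$ and satisfies the vanishing condition there. By (i) it has a transfer, whose restriction to the graph matches $f$.

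(iii) Multiply $f$ by the pull-back of a partition of unity as in (S3), and use (S2).
\end{proof}

\section{Proof of Theorem \ref{fourier}}\label{sec-fourier}

Irreducible real polynomials have degree at most 2. Parabolic descent therefore reduces the problem to $n\le2$, where zeta integrals are sufficient to solve it.

\subsection{Constant terms}\hfill

\medskip

Fix a partition $n=n_1+\dots+n_l$. On either side, let $X_M=X_{n_1}\times\dots\times X_{n_l}$ be the block diagonal subspace and $X_N$ the strictly upper block triangular one. Let $MN$ be the corresponding parabolic subgroup of $H$, and $K$ a maximal compact subgroup. Put
$$
f^M(x)=\int_K\int_{X_N}f\big(k\cdot(x+v)\big)\eta(k)\,dv\,dk\ ,\qquad x\in X_M\ .
$$
The orthogonal of $X_N$ is $X_M\oplus X_N$, so Fourier inversion gives
\begin{equation}\label{FM}
(\cF f)^M=\cF(f^M)\ .
\end{equation}

Let $x\in X_M$ have invariants $(P_1,\dots,P_l)$, with $P=P_1\cdots P_l$ regular. The linear map $\xi\mapsto\xi\cdot x$ from ${\rm Lie}\,N$ to $X_N$ has determinant a constant multiple of $R=\prod_{a<b}{\rm Res}(P_a,P_b)$, as one sees over $\bC$ for diagonal $x$. The map $g\mapsto g\cdot x-x$ is triangular with respect to the distance from the diagonal. So it is a diffeomorphism of $N$ onto $X_N$ with the same Jacobian. From $H=KNM$ we obtain
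\begin{equation}\label{OM}
\cO f(P)=c\,|R|\inv\,\cO f^M(P_1,\dots,P_l)\ ,
\end{equation}
where $c>0$ depends only on the space and the partition. On $X'$, both members are zero if $P$ has a root in $I$. This covers the case $X'_M=\varnothing$.

\begin{lemma}\label{levi}
Assume the first assertion of Theorem \ref{fourier} in ranks $n_1,\dots,n_l$. If $f$ and $f'$ match, then $\cO(\cF f)=\gamma^n\cO(\cF f')$ at every regular $P$ that is a product of real polynomials of these degrees.
\end{lemma}

\begin{proof}
By \eqref{OM} and continuity, $cf^M$ and $c'f'^M$ match. Taking orbital integrals in all factors but the $a$-th, we get matching functions on $X_{n_a}$ and $X'_{n_a}$. This operation commutes with the partial Fourier transform in the $a$-th factor. Hence that transform preserves matching, up to the constant $\gamma^{n_a}$. Apply this for each $a$, and use \eqref{FM} and \eqref{OM} again.
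\end{proof}

\subsection{Zeta integrals}\hfill

\medskip

We recall the functional equations of \cite{GJ} for one-dimensional representations. Consider the algebras $M_n(\bR)$, $M_n(\bC)$ and, for $n=2$, $\bH$. Their Fourier transforms are taken with the pairings $\tr xy$, $2\,{\rm Re}\,\tr xy$, $\tr xy$ and self-dual measures. Let $\nu$ be, respectively, $\det$, $|\det|^2$ and the reduced norm.

For $\delta=0,1$, the functions $z_s^\delta=(\sgn\nu)^\delta|\nu|^{s-n}$ extend meromorphically in $s$ as tempered distributions, and the Fourier transform of $z^\delta_{n-s}$ is $g(s)z^\delta_s$. In the three cases $g$ equals
$$
g_\bR^\delta=i^{n\delta}\prod_{k=0}^{n-1}\frac{\Gamma_\bR(1-s+k+\delta)}{\Gamma_\bR(s-k+\delta)}\ ,\qquad
g_\bC=\prod_{k=0}^{n-1}\frac{\Gamma_\bC(1-s+k)}{\Gamma_\bC(s-k)}\ ,\qquad
g_\bH=\frac{\Gamma_\bC(2-s)}{\Gamma_\bC(s)}\ .
$$
Here $\Gamma_\bR(s)=\pi^{-s/2}\Gamma(s/2)$ and $\Gamma_\bC(s)=\Gamma_\bR(s)\Gamma_\bR(s+1)=2(2\pi)^{-s}\Gamma(s)$. It follows that
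\begin{equation}\label{gammas}
g^0_\bR\,g^1_\bR=i^ng_\bC\ ,\qquad\text{and}\qquad g^0_\bR=g^1_\bR=-g_\bH\quad\text{if }n=2\ .
\end{equation}

Let $b(P)=(-1)^na_n$ be the product of the roots of $P$. For ${\rm Re}\,s\ge n$, set on either side
$$
\zeta^\delta(f,s)=\int\cO f\,(\sgn b)^\delta\,|b|^{s-n}\,J\,dP\ .
$$
By Lemma \ref{weyl}, this is a constant multiple of the pairing of $f$ with one of the distributions above, or with a tensor product of two of them.

\begin{lemma}\label{zeta}
If $n\le2$ and $f,f'$ match, then $\zeta^\delta(\cF f,s)=\gamma^n\zeta^\delta(\cF f',s)$ for $\delta=0,1$.
\end{lemma}

\begin{proof}
At lines 1, 2, $\omega\,(\sgn b)^\delta$ equals $\sgn\det A$ for $\delta=0$ and $\sgn\det B$ for $\delta=1$. The form $\langle\ ,\ \rangle$ pairs the $A$-variable with the $B$-variable. Hence
\begin{equation}\label{FE}
\zeta^\delta(\cF f,n-s)=i^ng_\bC(s)\,\zeta^{1-\delta}(f,s)\ .
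\end{equation}
On $X'$ we have $b=\eps^n|\det Z|^2$, and $\cF$ is the Fourier transform of $M_n(\bC)$ followed by the substitution $Z\mapsto\eps\bar Z$. Hence
$$
\zeta^\delta(\cF f',n-s)=g_\bC(s)\,\zeta^{\delta}(f',s)=\eps^ng_\bC(s)\,\zeta^{1-\delta}(f',s)\ .
$$
Matching functions have the same zeta integrals, and $\gamma=i\eps$. This gives the claim.

At line 4, $\zeta^\delta(\cF f,n-s)=g^\delta_\bR(s)\zeta^\delta(f,s)$. For $n=2$ the same holds on $X'$ with $g_\bH$, and we use \eqref{gammas}. For $n=1$ all the integrals vanish, because $\cO f=0$. Line 3 is identical, with the factors squared.
\end{proof}

\subsection{End of the proof}\hfill

\medskip

Let $f,f'$ match, and put $\Phi=\cO(\cF f)-\gamma^n\cO(\cF f')$. If $n=1$, Lemma \ref{zeta} and uniqueness for the Mellin transform on each half-line give $\Phi=0$.

Let $n=2$. By Lemma \ref{levi}, $\Phi$ is carried by the set $\{a_1^2<4a_2\}$ of polynomials without real roots. By Lemma \ref{weyl}, we may apply Lemma \ref{zeta} to the images of $f,f'$ under $\cF\inv\rho_1^k\cF$. This gives
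$$
\int_{a_1^2<4a_2}a_1^k\,a_2^{s-2}\,\Phi J\,dP=0\ ,\qquad k\in\bN,\ {\rm Re}\,s>2\ .
$$
By Mellin uniqueness, $a_2^{s-2}$ can be replaced by any $u(a_2)$ with $u\in C_c(0,\infty)$. On the domain of integration $a_1$ is bounded when $a_2$ is. So the Weierstrass approximation theorem gives $\Phi=0$.

For general $n$, Lemma \ref{levi} applies to the factorisation of $P$ into irreducible polynomials. This proves the first assertion.

Now let $f\in E$. Suppose first that $n=1$. At lines 3, 4, $f$ matches $0$, hence so does $\cF f$. At lines 1, 2, the condition $f\in E$ means that $\zeta^1(f,\cdot)=\eps\zeta^0(f,\cdot)$, and \eqref{FE} shows that $\cF$ preserves it.

For general $n$, consider a partition with $n_1=1$. By \eqref{OM}, $\cO f^M$ vanishes whenever the root of $P_1$ is in $I$. The partial Fourier transform in the first factor preserves this property, by the case $n=1$. Those in the other factors preserve it too, because $\cF$ preserves $\ker\cO$ by the first assertion. Hence $\cO(\cF f)(P)=0$ whenever $P$ has a root in $I$. \qed

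\section{Slices away from the nilpotent cone}\label{sec-slices}

The following is a standard form of Harish-Chandra descent, cf.\ \cite{AG2}. Here $Y$ is any of our spaces, primed or not, and $H$ is the group acting on it.

\begin{lemma}\label{slice}
Let $\pi:Y^U\to H/L$ be an equivariant Nash map, with $L$ reductive, and let $Z$ be its fibre over the base point. Then the functions $\cO f$, $f\in\cS(Y^U)$, are exactly the functions
$$
P\longmapsto\int_{L/T_P}g(l\cdot z)\,\omega(l\cdot z)\,dl\qquad(z\in Z,\ \rho(z)=P)
$$
with $g\in\cS(Z)$.
\end{lemma}

\begin{proof}
The action map $H\times Z\to Y^U$ is a principal $L$-bundle. For $\alpha\in\cS(H\times Z)$, put
$$
f(h\cdot z)=\int_L\alpha(hl\inv,l\cdot z)\,dl\ ,\qquad g(z)=\int_H\alpha(h,z)\eta(h)\,dh\ .
$$
By (S4), every $f$ and every $g$ arises in this way. The two orbital integrals agree by Fubini's theorem. Indeed $H$, $L$, $T_P$ are unimodular, and $\alpha$ is integrable on the closed submanifold $H\times L\cdot z$.
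\end{proof}

Let $U_n=\cA_n\setminus\{T^n\}$ at lines 1--3, and $U_n=\cA_n\setminus\{(T-\lambda)^n:\lambda\in\bR\}$ at line 4.

\begin{proposition}\label{flat}
Fix a line of Table \ref{list} and assume {\rm(T)} for it in all ranks less than $n$. At lines 1--3, assume also {\rm(T)} for line 4 in rank $n$. Then $(X_n,X_n')$ has {\rm(T)} over $U_n$.
\end{proposition}

\begin{proof}
We cover $U_n$ by finitely many open sets, over each of which Lemma \ref{slice} reduces (T) to a known case. Lemma \ref{formal} then concludes the proof.

\smallskip
{\it Polynomials with two coprime factors.} For $n=n_1+n_2$ with $n_1,n_2>0$, multiplication is a local diffeomorphism on the set of coprime pairs in $\cA_{n_1}\times\cA_{n_2}$. By (S4), its image is a finite union of open sets $U$ with a Nash section $P\mapsto(P_1,P_2)$. Such a section identifies $U$ with an open subset of $\cA_{n_1}\times\cA_{n_2}$.

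Let $e_P\in\bR[T]/P$ be congruent to $1$ modulo $P_1$ and to $0$ modulo $P_2$. For $x$ over $P\in U$, the element $\pi(x)=e_P(x^\natural)$ is an idempotent of $\fh$ that commutes with $x$. It has rank $n_1$ in each factor of $\fh_\bC$, so it ranges over one conjugacy class. The fibre over the standard idempotent is $(X_{n_1}\times X_{n_2})^U$, and on it $\omega$ is the product of the two transfer factors.

The same holds for $X'$. At lines 3, 4 with $n_1$ or $n_2$ odd, both $X'^U$ and the product are empty. So (T) holds over $U$ by Lemma \ref{formal} (i), (ii). It remains to cover the powers of an irreducible polynomial.

\smallskip
{\it Line 4.} Let $U$ be the set of polynomials without real roots. Let $\pi(x)$ be the real polynomial in $x$ that acts as $\pm i$ on the generalised eigenspaces with $\pm{\rm Im}\,\lambda>0$. In both $M_n(\bR)$ and $M_{n/2}(\bH)$, the square roots of $-1$ form one conjugacy class, with centraliser $M_{n/2}(\bC)$. The two slices coincide: each is the set of matrices in $M_{n/2}(\bC)$ with spectrum in the upper half-plane.

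\smallskip
{\it Line 3.} Over $U=\{P(0)\ne0\}$, take $\pi(A,B)=A$ on both sides. The slices $\{(1,B)\}$ are the two spaces of line 4, over $U$.

\smallskip
{\it Lines 1, 2.} For $\sigma=\pm1$, let $U$ be the set of $P$ without roots in $-\sigma[0,\infty)$. These two sets contain all the remaining polynomials. As at line 3, the slice in $X$ is $M_n(\bR)^U$, and $\omega=1$ on it.

For $x\in X'^U$, let $r\in M_n(\bC)$ be the square root of $\sigma x^2$ with spectrum in the right half-plane. It is a Nash function of $x$, and by uniqueness it commutes with $x$. Then $\pi(x)=xr\inv$ lies in $X'$ and has square $\sigma$. Thus $\pi(x)=Zj$ with $Z\bar Z=\eps\sigma$.

Such elements are the real structures on $\bC^n$ if $\eps\sigma=1$, and the quaternionic structures if $\eps\sigma=-1$. They form one orbit, except that there are none if $\eps\sigma=-1$ and $n$ is odd. Their centraliser $\fl\subset M_n(\bC)$ is $M_n(\bR)$ or $M_{n/2}(\bH)$ respectively, and $x\mapsto x^2$ identifies the slice with $\fl^U$. So the two slices either coincide or are those of line 4.
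\end{proof}

\section{A Geller-type formula made of remainder terms}\label{sec-geller}

In this section and in Subsection \ref{tangent}, at line 4 we assume $n\ge2$ and replace $X,X',V$ by their subspaces of trace zero. Then in all cases $q$ is a multiple of one of the $\rho_j$, and the common zero set $\cN\subset V$ of the $\rho_j$ is the nilpotent cone. We put $d=\dim V$ and $\Delta=\cF\inv q\cF$.

\begin{proposition}\label{geller}
For every $m\in\bN$ there are $D_0,\dots,D_n\in\cW^H$ such that, for every Schwartz function $f$ on $X$ or $X'$,
\begin{equation}\label{formula}
f=f_0+\sum_{j=1}^n\rho_j^m\,D_jf+\cF\inv\big(q^m\,\cF D_0f\big)\ ,
\end{equation}
where $f_0$ is a Schwartz function with $\cO f_0=0$.
\end{proposition}

\subsection{Tools for the proof of Proposition \ref{geller}}\hfill

\medskip

Here $\fh$ stands for $\fh_\bC$. By \cite{KR}, $\cN$ is a finite union of orbits. Each $x\in\cN$ belongs to an $\mathfrak{sl}_2$-triple $(x,h,y)$ with $h\in\fh$ and $y\in V$, where we allow the zero triple. If $V_y$ is the centraliser of $y$ in $V$, then $V=\fh\cdot x\oplus V_y$. The operator $1-\frac12\ad h$ is diagonalisable on $V_y$, with positive eigenvalues $w_1,\dots,w_c$.

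\begin{lemma}\label{weights}
For every $x\in\cN$, we have $w_1+\dots+w_c>d/2$.
\end{lemma}

This inequality is known, cf.\ \cite{Se,JR}. A short proof is given in the Appendix.

\begin{lemma}\label{vanishing}
Let $\ell$ be a vector in a $\cW$-module. If $\ell$ is annihilated by $\tau(\fh)$, by a power of each $\rho_j$ and by a power of $\Delta$, then $\ell=0$.
\end{lemma}

\begin{proof}
Suppose that $\ell\ne0$. The operators $\ad\rho_j$ and $\ad\Delta$ are locally nilpotent on $\cW$. So every vector in $\cW^H\ell$ satisfies the same hypotheses.

Let $\mathcal E$ be the Euler vector field. Then $q$, $h_0=\mathcal E+d/2$ and a multiple of $\Delta$ form an $\mathfrak{sl}_2$-triple in $\cW^H$. Replacing $\ell$ by a suitable $q^a\ell$, we can assume that $q\ell=0$. Then $q^N\Delta^N\ell$ is a nonzero multiple of $h_0(h_0-1)\cdots(h_0-N+1)\ell$, and it vanishes for large $N$. After applying a polynomial in $h_0$, we can therefore assume that
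\begin{equation}\label{euler}
\mathcal E\ell=(k-d/2)\ell\ ,\qquad k\ge0\ .
\end{equation}

The annihilator $\mathfrak a$ of $\ell$ in $\bC[V]$ is a proper $\fh$-stable ideal. Its zero set is a nonempty union of nilpotent orbits. Choose $x$ in an orbit that is open in this set. Let $\cR$ be the ring of holomorphic germs at $x$, and extend the scalars of the module from $\bC[V]$ to $\cR$. By flatness, the annihilator of $\ell$ becomes $\mathfrak a\cR$. In particular $\ell$ remains nonzero.

Let $v_1,\dots,v_c$ be an eigenbasis of $V_y$ for the $w_i$, and let $\xi$ range over a complement of the stabiliser $\fh_x$ in $\fh$. Then
$$
(\xi,t)\longmapsto\exp(\xi)\cdot\Big(x+\sum t_iv_i\Big)
$$
defines coordinates near $x$, in which the orbit is $\{t=0\}$. By the Nullstellensatz, a power of each $t_i$ annihilates $\ell$.

Consider $\Theta=\sum w_it_i\de_{t_i}$. We have $(1-\frac12\ad h)(x+\sum t_iv_i)=\sum w_it_iv_i$. Hence the value of $\Theta$ at the point $v$ with coordinates $(\xi,t)$ is $v-\frac12({\rm Ad}(\exp\xi)h)\cdot v$. So $\Theta-\mathcal E\in\cR\,\tau(\fh)$, and $\Theta\ell=\mathcal E\ell$.

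Take $\alpha$ of maximal length with $\ell'=t^\alpha\ell\neq0$. Since $t_i\ell'=0$ for all $i$, we have $\Theta\ell'=-(\sum w_i)\ell'$. On the other hand, \eqref{euler} gives $\Theta\ell'=(\sum w_i\alpha_i+k-d/2)\ell'$. It follows that $\sum w_i\le d/2$, against Lemma \ref{weights}.
\end{proof}

\subsection{Proof of Proposition \ref{geller}}\hfill

\medskip

Apply Lemma \ref{vanishing} to the class of $1$ in the quotient of $\cW$ by the left ideal generated by $\tau(\fh)$, the $\rho_j^m$ and $\Delta^m$. It shows that this ideal contains $1$. We transpose, noting that ${}^t\tau(\xi)=-\tau(\xi)$, and obtain
$$
1=C+\sum_j\rho_j^mD_j+\Delta^mD_0\ ,\qquad C\in\tau(\fh)\cW\ .
$$
Average this identity over a compact form of $H_\bC$. The elements $\rho_j$, $\Delta$ are invariant and the subspace $\tau(\fh)\cW$ is stable. So we can assume that $D_0,\dots,D_n\in\cW^H$. Finally, $f_0=Cf$ has zero orbital integrals by Lemma \ref{weyl}. \qed

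\section{Proof of Theorem \ref{main}}\label{sec-proof}

\subsection{The tangent spaces}\label{tangent}\hfill

\medskip

We prove (T) for $(X_n,X_n')$ by induction on $n$, first at line 4 and then at lines 1--3. It is trivial if $X'_n=\varnothing$.

At line 4, the full pair is the product of its trace zero part with $(\bR,\bR)$. Tensoring with a function of the trace, and restricting back, shows that Lemma \ref{weyl}, Theorem \ref{fourier} and Proposition \ref{flat} apply to the trace zero part. By Lemma \ref{formal} (i), it is enough to prove (T) for that part.

The argument that follows is valid for $(X,X')$ and, without change, for $(X',X)$. Let $\cT\subset E$ be the space of functions that have a transfer. For $f\in\cT$, set
$$
N_p(f)=\inf\big\{\|f'\|_{(p)}:f'\text{ matches }f\big\}\ .
$$
Each $N_p$ is a seminorm vanishing on $\ker\cO$. Both $\cT$ and $E$ are stable under $\cW^H$, and under multiplication by $u\circ\rho$ for $u$ tempered. By Theorem \ref{fourier}, they are stable under $\cF$ and $\cF\inv=\cF^3$. With $p^*=p+d+1$, we have
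\begin{equation}\label{loss}
\|\cF\inv g\|_{(p)}\le C_p\|g\|_{(p^*)}\ ,\qquad N_p(\cF\inv g)\le C_pN_{p^*}(g)\ .
\end{equation}

Let $E^\flat$ be the closed subspace of $E$ of functions vanishing to infinite order on $\cN\cap X$. By Proposition \ref{flat} and (S2), $E^\flat\subset\cT$. The matching pairs with first entry in $E^\flat$ form a Fr\'echet space. By the open mapping theorem, for each $p$ there is $r(p)\ge p$ such that
\begin{equation}\label{flatbound}
N_p(f)\le C_p\|f\|_{(r(p))}\ ,\qquad f\in E^\flat\ .
\end{equation}

Fix $\chi\in C_c^\infty(\bR^n)$ equal to $1$ near $0$, and let $\chi_t=\chi(\rho_1/t,\dots,\rho_n/t)$. The function $a_j^m\chi(a/t)$ on $\bR^n$ has $C^r$-norm $O(t^{m-r})$ as $t\to0$. So, for any Schwartz function $g$ on either side,
\begin{equation}\label{cutoff}
\lim_{t\to0}\|\rho_j^m\chi_t\,g\|_{(r)}=0\qquad\text{if }m>r\ .
\end{equation}

\begin{lemma}\label{dense}
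$\cT$ is dense in $E$.
\end{lemma}

\begin{proof}
Given $f\in E$ and $p$, use \eqref{formula} with $m>p^*$. The functions $D_jf$ and $\cF D_0f$ are in $E$. Multiply each of them by $1-\chi_t$, which puts it in $E^\flat$. The right-hand side of \eqref{formula} then becomes an element of $\cT$. By \eqref{cutoff} and \eqref{loss}, it tends to $f$ in the norm $\|\ \|_{(p)}$.
\end{proof}

\begin{lemma}\label{apriori}
For each $p$ there are $s$ and $C$ such that $N_p(f)\le C\|f\|_{(s)}$ for all $f\in\cT$.
\end{lemma}

\begin{proof}
Let $r=r(p^*)$ and fix $m>r$. Let $g\in\cT$, with a transfer $g'$. Then $\rho_j^m(1-\chi_t)g\in E^\flat$, while $\rho_j^m\chi_tg$ matches $\rho_j^m\chi_tg'$. By \eqref{flatbound},
$$
N_{p^*}(\rho_j^mg)\le C_{p^*}\big\|\rho_j^m(1-\chi_t)g\big\|_{(r)}+\big\|\rho_j^m\chi_tg'\big\|_{(p^*)}\ .
$$
We have no bound on $g'$, but its contribution disappears as $t\to0$, by \eqref{cutoff}. Hence
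\begin{equation}\label{remainder}
N_{p^*}(\rho_j^mg)\le C_{p^*}\|\rho_j^mg\|_{(r)}\ ,\qquad g\in\cT\ .
\end{equation}

If $f\in\cT$, then $D_jf$ and $\cF D_0f$ are in $\cT$. By \eqref{formula}, \eqref{loss} and \eqref{remainder},
$$
N_p(f)\le C\sum_{j=1}^n\|\rho_j^mD_jf\|_{(r)}+C\,\|q^m\cF D_0f\|_{(r)}\ .
$$
The right-hand side is a continuous seminorm on $\cS(X)$.
\end{proof}

Let $\cM$ be the Fr\'echet space of matching pairs. By Lemma \ref{apriori}, the first projection $\cM\to\cT$ is open when $\cT$ carries the topology of $\cS(X)$. So $\cT$ is isomorphic to a quotient of $\cM$ by a closed subspace. It is therefore complete, hence closed in $E$. By Lemma \ref{dense}, $\cT=E$. Together with the same conclusion for $(X',X)$, this completes the induction.

\subsection{The symmetric spaces}\hfill

\medskip

Choose $n+1$ distinct numbers $c\in(-1,1)$. For each of them and each $k$, let $U$ be the set of polynomials with $k$ roots in $\{{\rm Re}\,\lambda<c\}$ and $n-k$ roots in $\{{\rm Re}\,\lambda>c\}$. These sets cover $\cA_n$. By Lemma \ref{formal} (iii), it suffices to prove (T) for $(S,S')$ over each of them.

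Over $U$ we have a Nash factorisation $P=P_1P_2$. As in Proposition \ref{flat}, we apply Lemma \ref{slice} to $\pi(s)=e_P(s^\natural)$. A point of the slice is a pair $(s_1,s_2)$ with $\theta(s_a)=s_a\inv$ and with the spectra of $s_1^\natural$, $s_2^\natural$ in the two half-planes. Since $s^\natural\pm1=(s\pm1)^2/2s$, the elements $1-s_1$ and $1+s_2$ are invertible. So we can write uniquely
$$
s_1=-\kappa(x_1)\ ,\qquad s_2=\kappa(x_2)\ ,\qquad\kappa(x)=(1+x)(1-x)\inv\ ,
$$
with $\theta(x_a)=-x_a$ and $1-x_a^2$ invertible. Conversely, such pairs lie in the symmetric space, because $\kappa(x)=(1+x)\theta(1+x)\inv$ gives $\tr(\kappa(x)\iota)=0$.

Now
$$
\kappa(x)=(1+x^2)(1-x^2)\inv+2x(1-x^2)\inv\ ,
$$
and the first summand is $\kappa(x)^\natural$. Thus the maps $\lambda\mapsto\mp(1+\lambda)/(1-\lambda)$ on the roots identify an open set $\tilde U\subset\cA_k\times\cA_{n-k}$ with $U$, preserving regularity. The two slices are $(X_k\times X_{n-k})^{\tilde U}$ and $(X'_k\times X'_{n-k})^{\tilde U}$.

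The second summand shows that, at lines 1, 2, $\omega(\kappa(x))=\omega(x)\,\sgn\det(1-AB)$. So the transfer factor of $S$ agrees with that of $X_k\times X_{n-k}$ up to a locally constant sign on $\tilde U$, which does not affect (T). By Subsection \ref{tangent} and Lemma \ref{formal} (i), (ii), property (T) holds over $U$.

\subsection{Compact supports}\hfill

\medskip

The transfer of a compactly supported function $f$ can be multiplied by $u\circ\rho$, where $u\in C_c^\infty(\cA_n)$ equals $1$ on $\rho({\rm supp}\,f)$. So the next lemma finishes the proof of Theorem \ref{main}.

\begin{lemma}
Let $Y$ be one of $S,S',X,X'$ at lines 1--3. If $f\in\cS(Y)$ is supported over a compact set $\Lambda\subset\cA_n$, there is $g\in C_c^\infty(Y)$ with $\cO g=\cO f$.
\end{lemma}

\begin{proof}
Denote by $H$ the group acting on $Y$, and fix a Euclidean norm on $\cC$. The set $\Gamma=\{x\in\cC:|h\cdot x|\ge|x|\ \forall h\in H\}$ is a closed cone, and it meets every orbit closure. If all homogeneous invariants of positive degree vanish at $x$, then $0\in\overline{H\cdot x}$ by \cite{Bi}. So they have no common zero on $\Gamma\setminus\{0\}$. By homogeneity, a subset of $\Gamma$ on which the invariants are bounded is bounded.

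The invariants on $\cC$ are generated by the traces of words in $x$ and $\iota$. On $Y$, such a word reduces to $\pm x^k\iota^\delta$. Averaging with $\theta$ shows that its trace is that of $\iota^\delta$ times a polynomial in $x^\natural$. Hence it is a polynomial in the coefficients of $\rho(x)$.

It follows that $\rho\inv(\Lambda)\subset H\cdot\Omega$, where $\Omega$ is the intersection of $Y$ with a large open ball. Then $f\in\cS(H\cdot\Omega)$. By (S4), $f(x)=\int_H\alpha(h,h\inv\cdot x)\,dh$ with $\alpha\in\cS(H\times\Omega)$. The function $g(x)=\int_H\alpha(h,x)\eta(h)\,dh$ has the same orbital integrals as $f$, and it belongs to $\cS(\Omega)\subset C_c^\infty(Y)$.
\end{proof}

\section{Appendix. The weights of transversal slices}

We prove Lemma \ref{weights}, working over $\bC$. The trace of $\ad h$ is zero on $V$ and on $\fh$, and the isomorphism $\fh/\fh_x\to\fh\cdot x$ raises weights by $2$. So
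$$
\tr(\ad h|V_y)=-\tr(\ad h|\fh\cdot x)=\tr(\ad h|\fh_x)-2(d-c)\ .
$$
Hence $\sum w_i=d-\frac12\tr(\ad h|\fh_x)$, and we must show that $\tr(\ad h|\fh_x)<d$.

In a finite-dimensional $\mathfrak{sl}_2$-module, the trace of $h$ on the kernel of $x$ is the codimension of that kernel. For $V=\mathfrak{sl}_n$, the trace in question is thus the dimension of the orbit of $x$, which is less than $d$.

For $V=M_n(\bC)^2$, let $\fg=\mathfrak{gl}_{2n}$, so that $\dim\fg=2d$, and normalise $\iota$ so that $\iota^2=1$. Then
$$
2\,\tr(\ad h|\fh_x)=2d-\dim\fg_x+\beta\ ,\qquad\beta=\tr(\theta\circ\ad h|\fg_x)\ .
$$
It suffices to prove that $\beta\le0$.

Decompose $\bC^{2n}$ into $\iota$-stable irreducible $\mathfrak{sl}_2$-modules $W_a$. Let $r_a=\dim W_a$, and let $\sigma_a=\pm1$ be the eigenvalue of $\iota$ on the highest weight vector $e_a$. Put $\mu_{ab}=\min(r_a,r_b)$. The maps $W_b\to W_a$ commuting with $x$ have a basis indexed by $0\le k<\mu_{ab}$, the $k$-th map sending the lowest weight vector of $W_b$ to $y^ke_a$. This map has weight $r_a+r_b-2-2k$, and $\theta$ acts on it by $(-1)^{k+r_b-1}\sigma_a\sigma_b$.

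If $r_a+r_b$ is odd, the contributions of $(a,b)$ and $(b,a)$ to $\beta$ cancel. Otherwise the contribution of $(a,b)$ is
$$
-\sigma_a\sigma_b\,\mu_{ab}\quad(r_a,r_b\text{ even})\ ,\qquad\sigma_a\sigma_b\,(r_a+r_b-1-\mu_{ab})\quad(r_a,r_b\text{ odd})\ .
$$
Since $\sum_{r_a\text{ odd}}\sigma_a=\tr\iota=0$, the terms $\sigma_a\sigma_b(r_a+r_b-1)$ add up to zero. Therefore
$$
\beta=-\sum_{r_a\equiv r_b\ ({\rm mod}\ 2)}\sigma_a\sigma_b\min(r_a,r_b)\le0\ ,
$$
because $\min(r,r')$ is a positive semidefinite kernel. \qed

\begin{thebibliography}{FMW}

\bibitem[AG1]{AG1} A. Aizenbud, D. Gourevitch, Schwartz functions on Nash manifolds, {\it Int. Math. Res. Not.} (2008), rnm155.

\bibitem[AG2]{AG2} A. Aizenbud, D. Gourevitch, Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet--Rallis's theorem, {\it Duke Math. J.} 149 (2009), 509--567.

\bibitem[AG3]{AG3} A. Aizenbud, D. Gourevitch, The de-Rham theorem and Shapiro lemma for Schwartz functions on Nash manifolds, {\it Israel J. Math.} 177 (2010), 155--188.

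\bibitem[AG4]{AG4} A. Aizenbud, D. Gourevitch, Smooth transfer of Kloosterman integrals (the Archimedean case), {\it Amer. J. Math.} 135 (2013), 143--182.

\bibitem[Bi]{Bi} D. Birkes, Orbits of linear algebraic groups, {\it Ann. of Math.} 93 (1971), 459--475.

\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy, {\it Real algebraic geometry}, Springer, 1998.

\bibitem[Bo]{Bo} A. Bouaziz, Int\'egrales orbitales sur les alg\`ebres de Lie r\'eductives, {\it Invent. Math.} 115 (1994), 163--207.

\bibitem[CL]{CL} P.-H. Chaudouard, H. Li, Une formule des traces pour les espaces sym\'etriques. Le cas de Guo--Jacquet, arXiv:2602.06617.

\bibitem[FMW]{FMW} B. Feigon, K. Martin, D. Whitehouse, Periods and nonvanishing of central $L$-values for $\GL(2n)$, {\it Israel J. Math.} 225 (2018), 223--266.

\bibitem[FRY]{FRY} V. Fischer, F. Ricci, O. Yakimova, Nilpotent Gelfand pairs and spherical transforms of Schwartz functions I. Rank-one actions on the centre, arXiv:1002.3630.

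\bibitem[Ge]{Ge} D. Geller, Fourier analysis on the Heisenberg group. I. Schwartz space, {\it J. Funct. Anal.} 36 (1980), 205--254.

\bibitem[GJ]{GJ} R. Godement, H. Jacquet, {\it Zeta functions of simple algebras}, Lecture Notes in Math. 260, Springer, 1972.

\bibitem[Gu]{Gu} J. Guo, On a generalization of a result of Waldspurger, {\it Canad. J. Math.} 48 (1996), 105--142.

\bibitem[J]{J} H. Jacquet, Sur un r\'esultat de Waldspurger, {\it Ann. Sci. \'Ecole Norm. Sup.} 19 (1986), 185--229.

\bibitem[JR]{JR} H. Jacquet, S. Rallis, Uniqueness of linear periods, {\it Compositio Math.} 102 (1996), 65--123.

\bibitem[KR]{KR} B. Kostant, S. Rallis, Orbits and representations associated with symmetric spaces, {\it Amer. J. Math.} 93 (1971), 753--809.

\bibitem[LS]{LS} T. Levasseur, J. T. Stafford, Invariant differential operators on the tangent space of some symmetric spaces, {\it Ann. Inst. Fourier} 49 (1999), 1711--1741.

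\bibitem[Se]{Se} J. Sekiguchi, Invariant spherical hyperfunctions on the tangent space of a symmetric space, {\it Adv. Stud. Pure Math.} 6 (1985), 83--126.

\bibitem[Sh]{Sh} D. Shelstad, Characters and inner forms of a quasi-split group over $\bR$, {\it Compositio Math.} 39 (1979), 11--45.

\bibitem[Tr]{Tr} F. Tr\`eves, {\it Topological vector spaces, distributions and kernels}, Academic Press, 1967.

\bibitem[Wa]{Wa} J.-L. Waldspurger, Le lemme fondamental implique le transfert, {\it Compositio Math.} 105 (1997), 153--236.

\bibitem[X]{X} H. Xue, On the global Gan--Gross--Prasad conjecture for unitary groups: approximating smooth transfer of Jacquet--Rallis, {\it J. Reine Angew. Math.} 756 (2019), 65--100.

\bibitem[Z1]{Z1} C. Zhang, On the smooth transfer for Guo--Jacquet relative trace formulae, {\it Compositio Math.} 151 (2015), 1821--1877.

\bibitem[Z2]{Z2} C. Zhang, On linear periods, {\it Math. Z.} 279 (2015), 61--84.

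\bibitem[Zh]{WZ} W. Zhang, Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups, {\it Ann. of Math.} 180 (2014), 971--1049.

\end{thebibliography}

\end{document}
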